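\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fY}{\mathfrak{Y}}
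\newcommand{\fC}{\mathfrak{C}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Gm}{\widehat{\mathbf{G}}_m}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Siegel modular forms at the boundary of weight space]{Overconvergent Siegel modular forms at the boundary of weight space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p$ odd, we prove the analogue for Siegel cusp forms of any genus of Coleman's conjecture on the existence of overconvergent modular forms in characteristic $p$. We deduce that the cuspidal eigenvariety of Andreatta, Iovita and Pilloni extends, together with its families of forms, over the whole adic weight space.
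\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about $p$-adic families of modular forms comes from the Fredholm series of $U_p$, viewed as a function of the weight. For elliptic modular forms, Coleman showed that its coefficients lie in the Iwasawa algebra, so that it can be reduced modulo $p$. In an unpublished note (see \cite[\S1.1]{JN19}) he conjectured that this reduction is the Fredholm series of a compact operator on a Banach space of overconvergent modular forms over $\F_p((T))$. Andreatta, Iovita and Pilloni proved this in \cite{AIP18}. Their forms lie over points of characteristic $p$ at the boundary of weight space, and the eigencurve extends over these points.

Now let $p$ be odd and let $g\geq2$. A component of the weight space for Siegel modular forms of genus $g$ is the rigid generic fiber of $\Lambda=\Z_p[[T_1,\dots,T_g]]$. It is the complement of the divisor $p=0$ in the quasi-compact adic space $\cW=\Spa(\Lambda,\Lambda)^{\an}$. In \cite{AIP15}, the same authors construct overconvergent Siegel cusp forms for all weights of characteristic $0$, a compact operator $U=U_1\cdots U_g$ on them, and an eigenvariety. The construction starts by extending the weight to an analytic function on a thickening of $(\Z_p^\times)^g$, which cannot be done on the divisor $p=0$. The analogue of Coleman's conjecture is the following statement.

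\begin{conjecture*}
There are Banach modules of overconvergent Siegel cusp forms for all weights in $\cW$, on which $U$ is compact, and which extend those of \cite{AIP15}. In particular, the cuspidal eigenvariety extends over $\cW$.
\end{conjecture*}

This article gives a proof. By a weight we mean a continuous homomorphism $\kappa:\Lambda\to R$ to a complete Tate ring, in which $p$ need not be invertible.

\begin{thm*}
The conjecture holds for every $g$ and every tame level $N\geq3$ prime to $p$, in the following form.
\begin{enumerate}
\item For every weight $\kappa:\Lambda\to R$, Hida's module of $p$-adic cusp forms of weight $\kappa$ has a canonical Hecke-stable submodule $S^\dagger_\kappa(R)$. It is a union of orthonormalizable Banach modules $S_{\kappa,r}(R)$, $r>0$, which commute with base change. The operator $U$ is compact on $S_{\kappa,r}(R)$ for $r$ small.
\item There is a series $P=\sum c_nt^n\in\Lambda[[t]]$ such that $\det(1-tU\mid S_{\kappa,r}(R))=\kappa(P)$ for all such $\kappa$ and $r$. If $\fm=(p,T_1,\dots,T_g)$, there are constants $c,C>0$ such that
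\[
c_n\in\fm^{\lceil c\,n^{1+1/g^2}-Cn\rceil}\qquad\text{for all }n.
\]
\item Over the affinoid opens and the points of the rigid weight space, $S^\dagger_\kappa(R)$ is the module of locally analytic overconvergent cusp forms of \cite{AIP15}.
\item The finite slope parts of the $S^\dagger_\kappa(R)$ define an eigenvariety $\mathcal E\to\cW$, equidimensional of dimension $g$. Its locus $p\neq0$ is Zariski dense, and is the eigenvariety of \cite{AIP15}.
\end{enumerate}
\end{thm*}

Part (2) bounds the number of slopes below a given size at every weight (Corollary \ref{slopes}). We do not determine the slopes themselves. For $g=2$ we check that infinitely many nonordinary eigenforms of finite slope occur in characteristic $p$ (Proposition \ref{example}).

\subsection{Previous results}

Overconvergent forms at the boundary of weight space were constructed for modular curves in \cite{AIP18} and for Hilbert modular varieties in \cite{AIP16}. In both cases the Igusa tower has abelian Galois group, and the modular sheaves are line bundles. For Siegel varieties there are other constructions in characteristic $0$, due to Brinon--Mokrane--Tilouine \cite{BMT}, Diao--Rosso--Wu \cite{DRW21} and Boxer--Pilloni \cite{BP21}. The ordinary part is defined over $\Lambda$ by work of Hida and Pilloni \cite{Hid02,Pil12}. We are not aware of an earlier construction of nonordinary overconvergent Siegel forms on the divisor $p=0$ for any $g\geq2$.

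On the side of Betti cohomology, Liu, Wan and Xiao \cite{LWX17} proved a sharp estimate of the kind in part (2) for definite quaternion algebras. Johansson--Newton \cite{JN19} and Gulotta \cite{Gul19} constructed eigenvarieties with points of characteristic $p$ for classes of groups which include $\mathrm{GSp}_{2g}$. These works interpolate cohomology classes and Hecke eigenvalues, but do not produce Siegel modular forms or their $q$-expansions.

\subsection{The ideas of the proof}

We construct a basis of the module of $\Lambda$-adic cusp forms, in the spirit of the expansions of \cite{Kat73}. Each basis element has a degree, and $U$ divides degrees by at least $2$, up to an error which is linear in the $\fm$-adic precision. The overconvergent forms are those whose coordinates decay exponentially in the degree.

The first step is to define degrees for functions on the Igusa tower without inverting $p$. A point of the tower is an isomorphism $\iota:\wh G\to\Gm^g$, where $G$ is the universal semiabelian scheme. By Cartier duality, the Taylor coefficients of $\iota$ generate the functions on the tower. This description goes back to Katz \cite{Kat77}, and has been developed in families by Graham, van Hoften and Howe \cite{GHH25}. We give a coefficient of order $n$ the degree $n$. Since $G$ is algebraic, Eisenstein's theorem on algebraic power series shows that the natural operations increase degrees at most linearly.

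The second step is to trivialize the modular sheaves of all weights at once. Let $I$ be the pro-$p$ Iwahori subgroup of $\GL_g(\Z_p)$. By averaging, as in the proof of Hilbert's Theorem 90, we construct locally an equivariant function $\theta$ from the tower to $\Z_p[[I]]^\times$ which is overconvergent and congruent to $1$ modulo the maximal ideal. A \v Cech complex with coefficients in $\Z_p[[I]]$ then becomes a small perturbation of a complex in characteristic $p$, which is controlled by coherent cohomology. This gives an overconvergent form of Hida's freeness theorem.

Finally, $U$ contracts degrees on the base because it divides the valuation of the Hasse invariant by at least $p$. In the directions of the flag variety it contracts by a calculation in the Iwasawa algebra, of the kind made in \cite{LWX17,JN19}.

\subsection{Structure of the article}

In \S2 we set up the language of linear growth and recall the geometry we need. The function $\theta$ is constructed in \S3, and the basis in \S4. The Hecke operators are estimated in \S5. In \S6 we compare with \cite{AIP15}, and in \S7 we deduce the theorem. The appendix, \S8, contains the proofs of the algebraic lemmas stated in \S2.

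\subsection{Notations and conventions}

We fix an odd prime $p$, an integer $g\geq2$, and $N\geq3$ prime to $p$. The letter $C$ denotes a positive constant, which may change from line to line.

In $\GL_g(\Z_p)$, let $\bB=\bT\bN$ be the upper triangular subgroup, let $I$ be the subgroup of matrices which are upper triangular unipotent modulo $p$, and let $I^-\subset I$ be the lower triangular unipotent subgroup. Write $\bT=\Delta\times\bT_1$, with $\Delta$ finite and $\bT_1=\bT\cap I$, so that $I=\bN\bT_1I^-$. The rings $\Omega=\Z_p[[I]]$ and $\Lambda=\Z_p[[\bT_1]]$ are local, with maximal ideals $\fa$ and $\fm$. Nonpositive powers of an ideal are the unit ideal.

The group $I_0=1+p\mathrm M_g(\Z_p)$ is uniform. As an ordered basis $\gamma_1,\dots,\gamma_{g^2}$ we take the matrices $1+p\mathbf e_{kl}$, first those with $k<l$, then $k=l$, then $k>l$. Put $\bb^\beta=\prod_j(\gamma_j-1)^{\beta_j}$. By \cite[\S7.4]{DDMS}, an element of $\Z_p[[I_0]]$ is uniquely a sum $\sum a_\beta\bb^\beta$, and it lies in the $n$-th power of the maximal ideal $\fa_0$ if and only if $v_p(a_\beta)+|\beta|\geq n$ for all $\beta$.

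A \emph{filtered module} is a $\Z_p$-module $M$ which is separated and complete for an exhaustive decreasing filtration $(M_n)_{n\in\Z}$, with $p^kM_n\subset M_{n+1}$ for some fixed $k$. We put $v(x)=\sup\{n:x\in M_n\}$ and $\cO\hot M=\varprojlim\cO\otimes M/M_n$. A complete local ring is filtered by the powers of its maximal ideal. For a weight $\kappa:\Lambda\to R$ we filter $R$ by $\varpi^nR_0$, where $R_0\supset\kappa(\Lambda)$ is a ring of definition and $\varpi\in R_0$ is a pseudouniformizer. There is then $\epsilon>0$ with
\begin{equation}\label{eps}
v(\kappa(\lambda))\geq\epsilon\,v(\lambda)-1\qquad(\lambda\in\Lambda).
\end{equation}
We fix a character $\chi:\Delta\to\Z_p^\times$, that is, a component of weight space. We also write $\kappa$ for the character of $\bB$ which is $\chi$ on $\Delta$, $\kappa$ on $\bT_1$ and trivial on $\bN$.

\section{Basic set up}

This section introduces the bookkeeping used throughout the article. Lemmas \ref{hens}--\ref{trace} are elementary, and are proved in the appendix.

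\subsection{Growth rings}

A \emph{growth ring} is a $p$-torsionfree, $p$-adically complete commutative ring $\cO$ with a family of topological generators over $\Z_p$. Each generator has a degree in $\Z_{\geq1}$, and there are finitely many of each degree. Let $F_n\cO$ be the $\Z_p$-span of the monomials of degree at most $n$, and set
\[
\cO_C(n)=\Big\{\sum_{m\geq0}p^mf_m:f_m\in F_{n+Cm}\cO\Big\},\qquad\cO^\dagger=\bigcup_C\cO_C(C).
\]
The $\cO_C(n)$ are compact, and $\cO_C(n)\cO_C(n')\subset\cO_C(n+n')$. Direct factors and completed tensor products carry the evident generators. For a filtered module $M$, let $\cO^\dagger(M)\subset\cO\hot M$ be the set of sums
\[
\sum_{n\geq n_0}y_n,\qquad y_n\in F_{C(|n|+1)}\cO\otimes M_n,
\]
for some $n_0$ and $C$.

A $\Z_p$-linear map $\cO\to\cO'$ is \emph{moderate} if for some $C$ it sends $F_n\cO$ into $\cO'_C(C(n+1))$ for all $n$. It then sends $\cO_{C_1}(n)$ into $\cO'_{C_2}(C_2(n+1))$, with $C_2$ depending only on $C$ and $C_1$. Hence moderate maps can be composed, and they send $\cO^\dagger(M)$ into $\cO'^\dagger(M)$. A ring homomorphism is moderate if it sends the generators of degree $w$ into $\cO'_C(Cw)$. Two families of generators are \emph{equivalent} if the identity is moderate in both directions.

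\begin{lem}\label{hens}
The pair $(\cO^\dagger,p\cO^\dagger)$ is henselian. Suppose $\cO$ is the $p$-adic completion of a subalgebra of $\cO^\dagger$ containing the generators, or is a direct factor of such a ring. Then $\cO^\dagger/p=\cO/p$. In particular, $\cO^\dagger$ contains the idempotents of $\cO$, and $\cO^\dagger\cap\cO^\times=(\cO^\dagger)^\times$.
\end{lem}

A \emph{dagger algebra} is a $p$-torsionfree quotient $A$ of a Monsky--Washnitzer algebra $\Z_p[x_1,\dots,x_m]^\dagger$. We use the following standard facts \cite{MW68,vdP86}. Such a ring is noetherian, a finite $p$-torsionfree algebra over it is a dagger algebra, and any finite family which generates $A/p$ can serve as the $x_k$. For any choice of their degrees, $\wh A$ is a growth ring with $\wh A^\dagger=A$, and all homomorphisms of dagger algebras are moderate. We write $A^\dagger(M)$ for $\wh A^\dagger(M)$.

A power series $\sum_{\alpha\neq0}f_\alpha Z^\alpha$ over a growth ring is \emph{moderate} if $f_\alpha\in\cO_C(C|\alpha|)$ for some $C$ and all $\alpha$.

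\begin{lem}\label{series}
i. A composite of moderate series is moderate. If a tuple of moderate series has linear part in $\GL_n(\cO^\dagger)$, then its compositional inverse is moderate.

ii. (Eisenstein) Let $B$ be a ring, and let $f$ be an element of an \'etale $B[Z_1,\dots,Z_n]$-algebra equipped with a section over $Z=0$. Then the Taylor coefficients $f_\alpha$ are integer polynomials of degree $O(|\alpha|+1)$ in a fixed finite subset of $B$.
\end{lem}

\subsection{Controlled maps}

Let $\mathcal R$ be one of $\F_p,\Z_p,\Lambda,\Omega$. A \emph{based module} is a right module $M=\wh\bigoplus_ie_i\mathcal R$ together with degrees $d_i\geq0$, of which finitely many lie below any bound. Its reduction $\overline M$ modulo the maximal ideal is filtered by degree. A linear map $e_j\mapsto\sum_ie_ia_{ij}$ between based modules is \emph{$\rho$-controlled} if for some $C$
\[
d_i\leq\rho\,d_j+C(1+v(a_{ij}))\qquad\text{for all }i,j.
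\]
We say \emph{controlled} when $\rho=1$. The composite of a $\rho$-controlled map and a $\rho'$-controlled map is $\rho\rho'$-controlled. Over $\F_p$, a map is controlled if and only if it raises degrees by a bounded amount. A family $(x_i)$ in a filtered module \emph{decays exponentially} if $v(x_i)\geq rd_i-C$ for some $r>0$ and $C$.

\begin{lem}\label{perturb}
i. If the reduction of a controlled map has a controlled left (resp.\ right) inverse, then so does the map.

ii. The image of a controlled idempotent of $M$ is a based module, for which the inclusion and the projection are controlled. Its reduction has the filtration induced from $\overline M$.

iii. Let $M^0\to\dots\to M^m$ be a complex with controlled differentials. Suppose that, for some $c$, every cocycle of degree $\leq n$ in $\overline M^i$ with $i>0$ is the coboundary of an element of degree $\leq n+c$. Then the complex is the direct sum of its $\mathrm H^0$ and a contractible complex, and $\mathrm H^0$ is the image of a controlled idempotent of $M^0$.
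\end{lem}

\begin{lem}\label{basis}
Let $A$ be a dagger algebra with chosen generators and degrees. Then $\wh A$ has a topological basis of monomials $e_i$, of degrees $d_i$, such that for all large $C$
\[
\wh A_C(n)=\Big\{\sum a_ie_i:d_i\leq n+Cv_p(a_i)\Big\}.
\]
Consequently, $A^\dagger(M)$ consists of the elements whose coordinates decay exponentially, and left multiplication by an element of $A^\dagger(\Omega)$ on $\wh A\hot\Omega$ is controlled. A homomorphism $A\to A'$ which respects the $F_n$ modulo $p$ is controlled.
\end{lem}

\begin{lem}\label{trace}
Let $A,A'$ be as in Lemma \ref{basis}. Let $B$ be a finite projective $A$-algebra, $\tau:B\to A$ an $A$-linear map, $u:A'\to B$ a homomorphism, and $\rho\in\{1,1/p\}$. Suppose that for each generator $x$ of $A'$, of degree $w$, the element $u(x)^p$ is a root of a polynomial $t^m+a_1t^{m-1}+\dots+a_m$ with $a_k\in F_{kp\rho w}\wh A+pA$. Then for every $C$ there is $C'$ such that
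\[
\tau\big(\wh B_C(n)\cdot u(F_d\wh A')\big)\subset\wh A_{C'}(\rho d+C'(n+1))\qquad\text{for all }n,d\geq0.
\]
\end{lem}

\subsection{The Siegel variety}

Let $X$ be a smooth projective toroidal compactification over $\Z_p$ of the moduli space of principally polarized abelian varieties of dimension $g$ with full level $N$ structure \cite{FC90}. Let $D$ be the boundary, $G\to X$ the semiabelian scheme, and $\omega$ its bundle of invariant differentials. Let $H\subset X_{\F_p}$ be the divisor of the Hasse invariant. It is the pullback of an ample divisor $H^*$ under the map $\pi:X_{\F_p}\to X^*_{\F_p}$ to the minimal compactification. It has no component in common with $D$, since every boundary stratum is generically ordinary.

Over the formal ordinary locus we have the Igusa tower $\Ig=\Isom(\wh G,\Gm^g)$, where $\wh G$ is the formal group of $G$. It is a pro-\'etale torsor under $\GL_g(\Z_p)$, acting on the left. Let $\fY=I\backslash\Ig$, let $Y$ be its special fiber, and let $\overline Y$ be the normalization of $X_{\F_p}$ in $Y$. We use the same letter for a divisor on $X_{\F_p}$ and its pullback to $\overline Y$.

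\begin{lem}\label{vanish}
We have $\mathrm H^i(Y,\cO(-D))=0$ for $i>0$.
\end{lem}

\begin{proof}
The direct image of $\cO_Y$ on the ordinary locus is the bundle attached to a representation of $\GL_g(\F_p)$ over $\F_p$. Each Jordan--H\"older factor is the restriction of an algebraic representation $W$ of $\GL_g$. The attached bundle is the restriction of the automorphic bundle $\omega^W$, because the differential of $\iota$ trivializes $\omega$. By Lan's theorem \cite[Thm.~3.9]{Lan16}, $R^i\pi_*(\omega^W(-D))=0$ for every such $W$ and every $i>0$. The lemma follows since $X^*_{\F_p}\setminus H^*$ is affine.
\end{proof}

For a filtered module $M$, a \emph{function on $\Ig$ with values in $M$} is a section of $\cO_{\Ig}\hot M$. It is \emph{cuspidal} if it is a section of $\cO_{\Ig}(-D)\hot M$. For a weight $\kappa:\Lambda\to R$, or for the identity of $R=\Lambda$, Hida's module of $p$-adic cusp forms is
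\[
S_\kappa(R)=\{f:\Ig\to R\text{ cuspidal}:f(b\iota)=\kappa(b)^{-1}f(\iota)\text{ for }b\in\bB\}.
\]
Imposing the condition only for $b\in\bN\bT_1$ gives a module $S'_\kappa(R)$, of which $S_\kappa(R)$ is an eigenspace for $\Delta$.

\section{Overconvergence of the Igusa tower}

In this section $B$ is a dagger algebra, and $G$ is a semiabelian scheme of dimension $g$ over $B$ which is ordinary modulo $p$. We assume that $G$ has \emph{coordinates}. These are functions $Z_1,\dots,Z_g$ on an affine neighborhood of the zero section, which vanish on that section and define an \'etale map to $\mathbf A^g_B$. By Lemma \ref{series}.ii, the formal group law of $G$ is moderate, and so is the map on formal groups induced by any homomorphism between two such schemes. We write $W_1,\dots,W_g$ for the usual coordinates on $\Gm^g$.

\subsection{A moderate retraction}

Let $\cD$ be the algebra of distributions of $\wh G^g$. It is free over $B$, with basis $(b_\alpha)$ dual to the monomials in the $g^2$ coordinates. By Cartier duality it represents $\mathrm{Hom}(\wh G,\Gm^g)$. The universal homomorphism is given by
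\[
\iota^*W_k=\sum_{\beta\neq0}b_{k,\beta}Z^\beta,
\]
where $b_{k,\beta}$ is the basis element dual to $Z^\beta$ on the $k$-th factor. We make the $p$-adic completion $\wh\cD$ a growth ring by adding to the generators of $B$ the $b_{k,\beta}$, in degree $|\beta|$. Lemma \ref{hens} applies to it.

As $G$ is ordinary, $\Spf\wh\cD$ is a pro-\'etale form of $\mathrm M_g(\Z_p)$ over $\Spf\wh B$, and $\Isom(\wh G,\Gm^g)$ is open and closed in it. An \emph{Igusa space} of $G$ is an open and closed formal subscheme $\cZ\subset\Isom(\wh G,\Gm^g)$ which surjects onto $\Spf\wh B$. The ring $\cO(\cZ)$ is a direct factor of $\wh\cD$, hence a growth ring. Over it $\iota$ is moderate by definition, and $\iota^{-1}$ is moderate by Lemmas \ref{hens} and \ref{series}.i.

\begin{prop}\label{retraction}
For every Igusa space $\cZ$ there is a moderate $\wh B$-linear map $\mu:\cO(\cZ)\to\wh B$ with $\mu(1)=1$.
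\end{prop}

\begin{proof}
Let $\lambda_\delta:\wh\cD\to\wh B$ be the coefficient of $b_\delta$. We first show that it is moderate. The element $\lambda_\delta(b_\alpha b_\beta)$ is the coefficient of $Z^\alpha Z'^\beta$ in the $\delta$-th power of the group law of $\wh G^g$. The group law is moderate and has linear part $Z+Z'$, so for a suitable $C$ its coefficients of order $n$ lie in $\wh B_C(C(n-1))$. Hence $\lambda_\delta(b_\alpha b_\beta)\in\wh B_C(C(|\alpha|+|\beta|-|\delta|))$, and it vanishes if $|\delta|>|\alpha|+|\beta|$. By induction,
\[
\lambda_\delta(b_{\alpha_1}\cdots b_{\alpha_m})\in\wh B_C\big(C(|\alpha_1|+\dots+|\alpha_m|-|\delta|)\big),
\]
so $\lambda_\delta$ is moderate.

Write $\cO(\cZ)=e\wh\cD$ with $e$ idempotent. By Lemma \ref{hens}, $e\in\wh\cD^\dagger$. Since $\cZ$ surjects onto the base, $e$ is nonzero over every residue field of $B/p$, so the $\lambda_\delta(e)$ generate the unit ideal of $B/p$. Choose a finite $B$-linear combination $\lambda$ of the $\lambda_\delta$ with $\lambda(e)\equiv1$ mod $p$. Then $\lambda(e)\in B^\times$, and we take for $\mu$ the restriction of $\lambda(e)^{-1}\lambda$ to $e\wh\cD$.
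\end{proof}

\subsection{Isogenies}

Base change along a homomorphism of dagger algebras clearly induces moderate maps. For isogenies we have the following result.

\begin{prop}\label{isogeny}
Let $\phi:G\to G'$ be an isogeny, where $G'$ also has coordinates, and let $a\in\mathrm M_g(\Z_p)$ have nonzero determinant. Suppose that over an Igusa space $\cZ$ of $G$ there is an isomorphism $\iota':\wh G'\to\Gm^g$ with $\iota'\circ\phi=a\circ\iota$. Then $\iota'$ is moderate over $\cO(\cZ)$.
\end{prop}

\begin{proof}
The local ring $\Z_p[[W]]$, with maximal ideal $\mathfrak n$, is finite free over itself through $a^*$, and $1$ is part of a basis. Let $\psi$ be the coordinate of $1$, so that $\psi\circ a^*=\mathrm{id}$. If $\mathfrak n^m$ is contained in the ideal generated by $a^*\mathfrak n$, then $\psi(\mathfrak n^{mk})\subset\mathfrak n^k$ for all $k$. Hence the coefficient $\psi_{\alpha\beta}$ of $W^\alpha$ in $\psi(W^\beta)$ satisfies
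\[
|\beta|\leq m\big(1+|\alpha|+v_p(\psi_{\alpha\beta})\big).
\]
The series $\iota'^{-1}\circ a=\phi\circ\iota^{-1}$ is moderate. Call its coefficients $s_\beta$. The coefficients of $\iota'^{-1}$ are then $\sum_\beta\psi_{\alpha\beta}s_\beta$, so $\iota'^{-1}$ is moderate by the inequality. By Lemmas \ref{hens} and \ref{series}.i, so is $\iota'$.
\end{proof}

Taking $\phi$ and $a$ to be the identity shows that, up to equivalence, the growth ring $\cO(\cZ)$ does not depend on the coordinates.

\subsection{A normal basis}

The group $I$ is an Igusa space of $\mathbf G_m^g$ over $\Z_p$. In this way $\cO(I)=\mathcal C(I,\Z_p)$ is a growth ring, with generators $\gamma\mapsto\prod_l\binom{\gamma_{kl}}{\beta_l}$. Thus $F_n\cO(I)$ consists of the restrictions of the $\Z_p$-valued polynomial functions of degree $\leq n$ on $\mathrm M_g(\Z_p)$.

\begin{thm}\label{theta}
Let $\cZ$ be an Igusa space which is an $I$-torsor. There is a unit $\theta$ of the ring $\cO(\cZ)^\dagger(\Omega)$ such that $\theta\equiv1$ mod $\fa$, and $\theta(\gamma\iota)=\gamma\,\theta(\iota)$ for $\gamma\in I$.
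\end{thm}

\begin{proof}
Write the elements of $I$ as $\gamma_1^{y_1}\cdots\gamma_{g^2}^{y_{g^2}}\sigma$, with $\sigma$ in a set of representatives of $I_0\backslash I$. Let $h_{\sigma,\beta}$ be the function on $\mathrm M_g(\Z_p)$ which is $\binom y\beta$ on $I_0\sigma$ and $0$ elsewhere. The tautological function $[\cdot]:I\to\Omega$ satisfies
\begin{equation}\label{taut}
[\cdot]-1=\sum_\sigma h_{\sigma,0}\otimes(\sigma-1)+\sum_{\sigma,\ \beta\neq0}h_{\sigma,\beta}\otimes\bb^\beta\sigma.
\end{equation}
The $y_j$ are locally analytic and $\Z_p$-valued. So there is $m$, independent of $\beta$, such that $\beta!\,h_{\sigma,\beta}$ is given on every coset of $p^m\mathrm M_g(\Z_p)$ by a power series of Gauss norm $\leq1$. By Amice's theorem \cite{Ami64}, the Mahler coefficient of index $\alpha$ of such a function is divisible by $\lfloor\alpha/p^m\rfloor!$. The corresponding coefficient of $h_{\sigma,\beta}$ therefore has valuation at least $\max(0,|\alpha|/C-C-|\beta|)$. This shows that
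\begin{equation}\label{amice}
h_{\sigma,\beta}\in\cO(I)_C(C(|\beta|+1)).
\end{equation}

The map $\cZ\times_B\cZ\to I$, $(\iota,\iota_2)\mapsto\iota\circ\iota_2^{-1}$, induces a moderate map on functions, by Lemma \ref{series}.i. Pull back $[\cdot]$ along it and apply the map $\mu$ of Proposition \ref{retraction} in the second variable. Call the result $\theta$, so that
\[
\theta(\iota)=\int[\iota\circ\iota_2^{-1}]\,d\mu(\iota_2).
\]
It is equivariant. Since $\mu(1)=1$ and $p\in\fa$, it follows from \eqref{taut} and \eqref{amice} that $\theta-1=\sum_{n\geq1}\theta_n$ with $\theta_n\in F_{Cn}\cO(\cZ)\otimes\fa^n$. Then $\theta^{-1}-1=\sum_{k\geq1}(1-\theta)^k$ has the same form.
\end{proof}

By a \emph{representation} of $I$ we mean a filtered module $V$ with an action of $I$ which preserves the filtration and is smooth on each $V/V_n$. The ring $\cO(\cZ)\hot\Omega$ acts on $\cO(\cZ)\hot V$. If $f:\cZ\to V$ is equivariant, then $\theta^{-1}f$ is invariant, and hence comes from the base. So the equivariant functions are exactly the $\theta x$ with $x\in\wh B\hot V$.

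\section{Cusp forms over the Iwasawa algebra}

We now glue the local trivializations of \S3 to obtain a basis of the module of cusp forms. We then describe overconvergence in terms of this basis.

\subsection{Charts}

A \emph{chart} is the zero divisor $E\subset X_{\F_p}$ of a section $s$ of an ample line bundle on $X$, subject to two conditions. First, $E$ contains no generic point of $X_{\F_p}$ or of $H$. Second, over the affine scheme $X_s$, the group $G$ has coordinates and $D$ has an equation $z$. A sum of charts is a chart.

Since $X$ is projective and $G$ is quasi-projective over $X$ \cite{Ray70}, coordinates and an equation for $D$ exist near any finite set of points. Prime avoidance then gives the following. \emph{Let $\Sigma\subset X_{\F_p}$ be a finite set containing the generic points of $X_{\F_p}$ and of $H$. Any closed subset of $X_{\F_p}$ which misses $\Sigma$ is contained in a chart which misses $\Sigma$.}

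For a chart $E$, let $A^0_E$ be obtained from $\cO(X_s)$ by inverting a lift of the Hasse invariant. Let $A_E$ be the finite \'etale algebra over its weak completion $(A^0_E)^\dagger$ which lifts $\cO(Y\setminus E)$. The divisor $H+E$ is ample on $\overline Y$, so its ring of sections is finitely generated. We can therefore choose generators and degrees for $A_E$ such that
\[
F_n(A_E/p)=\mathrm H^0\big(\overline Y,\cO(n(H+E))\big)\qquad(n\geq1).
\]
We give $\wh A_E$ the basis $(e_i)$ of Lemma \ref{basis}.

Let $\Ig_E$ be the restriction of $\Ig$ to the complement of $E$. It is an Igusa space over $(A^0_E)^\dagger$, and also over $A_E$, over which it is an $I$-torsor. The two growth structures are equivalent, because by Lemma \ref{hens} the \'etale algebra $A_E$ maps into the ring $\cO(\Ig_E)^\dagger$ defined by the first one. Choose $\theta_E$ as in Theorem \ref{theta}. The module of equivariant functions $\Ig_E\to\Omega$ and its cuspidal submodule are
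\[
\cM(E)=\theta_E\,(\wh A_E\hot\Omega)\qquad\text{and}\qquad z\cM(E).
\]
They are based modules over $\Omega$, with bases $(\theta_Ee_i)$ and $(z\theta_Ee_i)$.

\subsection{Gluing}

For a representation $V$, let $S(V)$ be the module of cuspidal $I$-equivariant functions $\Ig\to V$. Put $\bM=S(\Omega)$.

\begin{thm}\label{free}
The right $\Omega$-module $\bM$ is a based module, with a basis $(m_i)$ and degrees $(d_i)$ such that:

i. The number of $i$ with $d_i\leq n$ is $O(n^{g(g+1)/2})$.

ii. For every chart $E$, the restriction $\bM\to z\cM(E)$ is controlled, and $\bM\to\cM(E)$ has a controlled left inverse.

iii. For every representation $V$, the map $(x_i)\mapsto\sum m_ix_i$ is a bijection $\wh\bigoplus_iV\to S(V)$.
\end{thm}

\begin{proof}
Choose charts $E_0,\dots,E_m$ with empty intersection, and put $E_J=\sum_{j\in J}E_j$. Let $M^\bullet$ be the alternating \v Cech complex with terms $z\cM(E_J)$. Then $\bM=\mathrm H^0(M^\bullet)$.

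\textbf{Step 1.} The differentials are controlled. Indeed, if $E\leq E'$, the restriction map is the composite of the map induced by $A_E\to A_{E'}$ and left multiplication by $(z'\theta_{E'})^{-1}z\theta_E$. The latter element lies in $\cO(\Ig_{E'})^\dagger(\Omega)$ and is $I$-invariant. It is therefore fixed by the retraction $\mu$, and lies in $A_{E'}^\dagger(\Omega)$. Both maps are controlled by Lemma \ref{basis}.

\textbf{Step 2.} The hypothesis of Lemma \ref{perturb}.iii holds. Since $\theta_E\equiv1$, the complex $\overline M^\bullet$ is the \v Cech complex of $\cO_Y(-D)$. Up to a bounded shift, its filtration by degree is given by the subcomplexes $K_n^\bullet$ with terms
\[
\mathrm H^0\big(\overline Y,\cO(nH+nE_J-D)\big).
\]
The sheaves appearing here form a Koszul resolution of $\cO(nH-D)$, and they are acyclic for $n\gg0$ because $H+E_J$ is ample. Let $\pi_Y:\overline Y\to X^*_{\F_p}$ be the natural map. For $n\gg0$ we obtain
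\[
\mathrm H^i(K_n^\bullet)=\mathrm H^i\big(\overline Y,\cO(nH-D)\big)=\mathrm H^0\big(X^*_{\F_p},R^i\pi_{Y*}\cO(-D)\otimes\cO(nH^*)\big).
\]
By Lemma \ref{vanish}, for $i>0$ the coherent sheaf $R^i\pi_{Y*}\cO(-D)$ is supported on $H^*$. So it is killed by the $c$-th power of the Hasse invariant, for some $c$. The inclusion $K_n^\bullet\subset K_{n+c}^\bullet$ induces multiplication by this power, so it is zero on $\mathrm H^i$, as required.

\textbf{Step 3.} By Lemma \ref{perturb}, $\bM$ is a based module and a controlled direct summand of $M^0$, and $M^\bullet$ is the sum of $\bM$ and a contractible complex. The reduction $\overline\bM$ is $\mathrm H^0(Y,\cO(-D))$, filtered up to a bounded shift by the spaces $\mathrm H^0(\overline Y,\cO(nH-D))$. This gives i, since $\dim\overline Y=g(g+1)/2$. The \v Cech complex whose $\mathrm H^0$ is $S(V)$ is obtained from $M^\bullet$ by the additive functor $\wh\bigoplus\Omega\mapsto\wh\bigoplus V$. This gives iii.

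\textbf{Step 4.} Let $E$ be any chart. Adding it to the $E_j$ gives a second based structure $\bM'$ on $\bM$, for which $\bM'\to z\cM(E)$ is controlled. The identity $\bM'\to\bM$ is controlled, since it factors through $M^0$. The two filtrations on $\overline\bM$ agree up to a bounded shift, so the inverse is controlled by Lemma \ref{perturb}.i. This proves the first half of ii.

Finally, suppose $f\in\mathrm H^0(Y,\cO(-D))$ lies in $F_n(A_E/p)$. Since $\overline Y$ is normal and $H$ has no component in common with $E$ or $D$, we have $f\in\mathrm H^0(\overline Y,\cO(nH-D))$. So the filtration of $\overline\bM$ is induced from that of $A_E/p$, up to a bounded shift. The inclusion therefore has a controlled left inverse, and we conclude by Lemma \ref{perturb}.i.
\end{proof}

\subsection{The induced representation}

Let $V_R$ be the module of continuous functions $\Phi:I\to R$ with $\Phi(b\gamma)=\kappa(b)^{-1}\Phi(\gamma)$ for $b\in\bN\bT_1$. The group $I$ acts on it by right translation. Restriction identifies $V_R$ with $\mathcal C(I^-,R)$. It has the Mahler basis $\Phi_\beta=\binom y\beta$, where $y$ now denotes the $g(g-1)/2$ coordinates on $I^-$ defined by the lower triangular $\gamma_j$.

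To $f\in S'_\kappa(R)$ we attach the function $\widetilde f:\Ig\to V_R$ given by $\widetilde f(\iota)(\gamma)=f(\gamma\iota)$. This identifies $S'_\kappa(R)$ with $S(V_R)$. By Theorem \ref{free},
\begin{equation}\label{fib}
S'_\kappa(R)=\wh\bigoplus_{i,\beta}R\,f_{i\beta},\qquad\widetilde f_{i\beta}=m_i\Phi_\beta,
\end{equation}
and the basis for $R$ is the image of the basis for $\Lambda$.

Let $a=\mathrm{diag}(a_1,\dots,a_g)$, where the $a_k\in\Z_p$ are nonzero and have nondecreasing valuations. Then $aI^-a^{-1}\subset I^-$, and we define an operator $t_a$ on $V_R$ by $(t_a\Phi)(\gamma)=\Phi(a\gamma a^{-1})$ for $\gamma\in I^-$. We call $a$ \emph{strict} if the valuations are strictly increasing. Fix $\ell$ with $\fa^\ell\subset\fa_0\Omega$; it exists since $I/I_0$ is a finite $p$-group.

\begin{lem}\label{induced}
For $\xi\in\fa^n$, the matrices of $\xi$ and $t_a$ on $V_\Lambda$ satisfy
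\[
|\beta|+\lfloor n/\ell\rfloor\leq|\beta'|+v(\xi_{\beta\beta'}),\qquad|\beta|\leq\rho|\beta'|+v((t_a)_{\beta\beta'}).
\]
Here $\rho=1$ in general, and $\rho=1/2$ if $a$ is strict.
\end{lem}

\begin{proof}
The dual of $V_\Lambda$ is $\Lambda[[I^-]]$, and the basis dual to $(\Phi_\beta)$ consists of the $\bb^\beta$ which involve only lower triangular generators. Evaluation gives a surjection of right $\Omega$-modules $\Omega\to\Lambda[[I^-]]$. It sends $b\gamma$ to $\kappa(b)^{-1}\gamma$, for $b\in\bN\bT_1$ and $\gamma\in I^-$. By our ordering of the $\gamma_j$, the image of $\fa_0^k$ is
\[
\Fil^k=\Big\{\sum\lambda_\beta\bb^\beta:v(\lambda_\beta)+|\beta|\geq k\Big\}.
\]
This is stable under $I=\bN I_0$, because $\bN$ normalizes $\fa_0$. Hence $\bb^\beta\xi\in\Fil^{|\beta|+\lfloor n/\ell\rfloor}$, which is the first inequality.

The transpose of $t_a$ is conjugation by $a$ on $\Lambda[[I^-]]$. It raises $1+p\mathbf e_{kl}$ to the power $a_k/a_l$. So it sends each $\gamma_j-1$ into $\fa_0$, and into $\fa_0^2$ if $a$ is strict. Hence it sends $\bb^\beta$ into $\Fil^{|\beta|/\rho}$, which gives the second inequality.
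\end{proof}

\subsection{Overconvergent forms}

Let $\kappa:\Lambda\to R$ be a weight. We call $f\in S'_\kappa(R)$ \emph{overconvergent} if its restriction to $\Ig_E$ lies in $\cO(\Ig_E)^\dagger(R)$ for every chart $E$. We write $S^\dagger_\kappa(R)$ for the module of overconvergent elements of $S_\kappa(R)$. For example, when $R=\F_p((T))$ the condition says that $f=\sum T^nf_n$, where $f_n$ is a polynomial of degree $O(n)$ in the functions on the base and the Taylor coefficients of $\iota$.

\begin{prop}\label{decay}
For $f=\sum x_{i\beta}f_{i\beta}\in S'_\kappa(R)$, the following are equivalent.

a. $f\in\cO(\Ig_E)^\dagger(R)$ for some chart $E$.

b. $f\in z\,\cO(\Ig_E)^\dagger(R)$ for every chart $E$.

c. The $x_{i\beta}$ decay exponentially in $d_i+|\beta|$.
\end{prop}

\begin{proof}
For $0<r\leq\epsilon$ put $v_r(\sum x_\beta\Phi_\beta)=\inf_\beta(v(x_\beta)-r|\beta|)$, and let $V_r\subset V_R$ be the filtered module on which $v_r>-\infty$. By \eqref{eps} and Lemma \ref{induced},
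\[
v_r(\xi x)\geq v_r(x)+r\lfloor n/\ell\rfloor-1\qquad(\xi\in\fa^n).
\]
It follows that $\cO^\dagger(\Omega)$ preserves $\cO^\dagger(V_r)$ for every growth ring $\cO$. It also follows that controlled matrices over $\Omega$ preserve exponentially decaying families in $V_r$. Write $\widetilde f=\sum m_ix_i$. Condition c says that, for some $r$, the family $(x_i)$ decays exponentially in $V_r$.

Assume c. By Theorem \ref{free}.ii we have $\widetilde f=z\theta_Ex$ over $\Ig_E$, with $x\in A_E^\dagger(V_r)$. So $\widetilde f\in z\,\cO(\Ig_E)^\dagger(V_r)$, and evaluating at $1\in I$ gives b. Clearly b implies a.

Assume a. The action map $I\times\Ig_E\to\Ig_E$ is given by composition of power series, so it is moderate on functions. Hence the function $(\gamma,\iota)\mapsto f(\gamma\iota)$ is a sum over $n\geq n_0$ of elements of
\[
F_{C(|n|+1)}\cO(I)\otimes F_{C(|n|+1)}\cO(\Ig_E)\otimes\varpi^nR_0.
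\]
The matrix entries on $I^-$ are polynomials of degree $\leq g$ in $y$. So an element of $F_d\cO(I)$ restricts to a $\Z_p$-linear combination of the $\Phi_\beta$ with $|\beta|\leq gd$. This shows that $\widetilde f\in\cO(\Ig_E)^\dagger(V_r)$ for $r$ small. Then $x=\theta_E^{-1}\widetilde f$ lies in the same module and is invariant, so $x=\mu(x)\in A_E^\dagger(V_r)$. Applying the left inverse of Theorem \ref{free}.ii gives c.
\end{proof}

\section{Hecke operators}

The goal of this section is to estimate the Hecke operators in the basis \eqref{fib}.

\subsection{The correspondences}

We recall the definitions, following \cite{Hid02}, \cite{Pil12} and \cite[\S6]{AIP15}. Put $\fY^\circ=\fY\setminus D$. Let $1\leq i\leq g$, and set $s=2$ if $i<g$ and $s=1$ if $i=g$. Put $a=\mathrm{diag}(1_i,p1_{g-i})$. Let $p_1:\fC\to\fY^\circ$ classify the finite flat Lagrangian subgroups $L\subset G[p^s]$ such that
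\[
L[p]\oplus\iota^{-1}(\mu_p^i\times1)=G[p],
\]
and let $\phi:G\to G'=G/L$ be the universal isogeny. In Serre--Tate coordinates $p_1$ is the map $q_{jk}\mapsto q_{jk}^{p^s/a_ja_k}$. So it is finite flat, and its trace is divisible by $\prod_{j\leq k}(p^s/a_ja_k)$. Let $\tau$ be the trace divided by this number.

Let $\cZ\subset p_1^*\Ig$ be the open and closed locus where $a\circ\iota$ has kernel $L\cap\wh G$. On $\cZ$ there is a unique isomorphism $\iota':\wh G'\to\Gm^g$ with $\iota'\circ\phi=a\circ\iota$. The space $\cZ$ is a torsor over $\fC$ under $I\cap a^{-1}Ia$, and the class of $(G',\iota')$ defines $p_2:\fC\to\fY^\circ$. We have
\begin{equation}\label{Z}
I^-\cZ=\cZ,\qquad\bN\cZ=p_1^*\Ig.
\end{equation}
For $f\in S'_\kappa(R)$, let $f^\phi$ be the function of weight $\kappa$ on $p_1^*\Ig$ with $f^\phi(\iota)=f(\iota')$ on $\cZ$. The operator $\sT=U_i$ is
\begin{equation}\label{T}
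\sT f=\tau(f^\phi).
\end{equation}
The double coset operators prime to $Np$ have the same form, with $p_1$ \'etale and $a=1$. So do the elements $\delta\in\Delta$, with $\fC=\fY^\circ$ and $a=\delta$. By \cite{Hid02,Pil12}, these operators commute and preserve cusp forms, meaning that $\sT f$ extends to an element of $S'_\kappa(R)$. They generate the Hecke algebra, and $U=U_1\cdots U_g$.

A product $\sT=\sT_1\sT_2$ again has the form \eqref{T}. We compose the correspondences, the isogenies, the matrices $a$ and the maps $\tau$, and take $\cZ=\{\iota\in\cZ_1:\iota'\in\cZ_2\}$. Property \eqref{Z} persists, since $aI^-a^{-1}\subset I^-$ and $a^{-1}\bN a\subset\bN$ for all our matrices $a$. For $U$ the matrix is $\mathrm{diag}(1,p,\dots,p^{g-1})$, which is strict. In the rest of this section $\sT$ is any such product.

\begin{lem}\label{algebraic}
Let $E\supset D_{\F_p}$ and $E'$ be charts with $p_2(p_1^{-1}(Y\setminus E))\subset Y\setminus E'$. Then $p_1^{-1}(\Spf\wh A_E)=\Spf\wh B$ for a finite projective $A_E$-algebra $B$. The map $p_2$ comes from a homomorphism $A_{E'}\to B$, the isogeny $\phi$ is defined over $B$, and $\tau(B)\subset A_E$.
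\end{lem}

\begin{proof}
Take $\sT=U_i$. The pairs of finite flat subgroups $L_1\subset L$, with $L\subset G[p^s]$ Lagrangian and $L_1\subset G[p]$ of order $p^{2g-i}$, form a projective $A_E$-scheme. Its fibers in characteristic $p$ are finite because $G$ is ordinary. As $p$ lies in the Jacobson radical of $A_E$, the scheme is finite. The correspondence is open and closed in its completion, with $L_1=L[p]$. By henselianity it comes from a direct factor $B$. Flatness of $B$ and divisibility of the trace can be checked after completion.

This argument works over any dagger algebra in place of $A_E$, and so can be iterated. Finite \'etale correspondences are algebraized directly by henselianity. This treats all products. The abelian scheme $G'$ now defines a map $\Spec B\to X$, which sends all closed points into $\Spec A^0_{E'}$. We obtain $A^0_{E'}\to B$, which extends to the weak completion, and then to $A_{E'}$ by henselianity.
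\end{proof}

\subsection{The Hasse invariant}

Let $k$ be an algebraically closed valued field of characteristic $p$. For an ordinary abelian variety $G$ over $k$ with good reduction, let $h(G)\geq0$ be the valuation of its Hasse invariant.

\begin{lem}\label{hasse}
Let $G\to G'$ be the isogeny at a $k$-point of $\fC$, and suppose $G$ has good reduction. Then $h(G')\leq h(G)$. If $\sT=U$, then $h(G')\leq h(G)/p$.
\end{lem}

\begin{proof}
Let $G_1\to G_2$ be a separable isogeny, and let $\delta\in[0,\infty)$ be the valuation of its determinant on differentials. Since it commutes with Verschiebung, $h(G_1)=h(G_2)+(p-1)\delta$. So separable isogenies do not increase $h$. The dual of a purely inseparable isogeny of ordinary abelian varieties is separable, and $h$ is invariant under duality \cite[\S2.2]{Far11}. So purely inseparable isogenies do not decrease $h$.

It remains to treat $U_i$. Over $k$ we have $L=L^0\times L^{\mathrm{et}}$, with $L^{\mathrm{et}}\supset G[p]^{\mathrm{et}}$. Since $L$ is Lagrangian, $L^0\subset G[p]^0$. Put $G_2=G/(L^0\times G[p]^{\mathrm{et}})$. The isogeny $G_2\to G'$ is separable, and $G_2\to G/G[p]\cong G$ is purely inseparable. Hence $h(G')\leq h(G_2)\leq h(G)$. If $i=g$, then $G\cong G'^{(p)}$, so $h(G')=h(G)/p$.
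\end{proof}

\begin{lem}\label{charts}
The charts in Lemma \ref{algebraic} can be chosen so that $p_2^*:A_{E'}\to B$ satisfies the hypothesis of Lemma \ref{trace}, with $\rho=1$ in general and $\rho=1/p$ if $\sT=U$.
\end{lem}

\begin{proof}
Each component of $H$ in $\overline Y$ defines a valuation $\nu$ on the function field of a component of $\overline Y$. Extend it to an algebraic closure $k$. The generic abelian variety has good reduction at $\nu$, and $h(G)$ is the multiplicity $\nu(H)$ of the component. There are finitely many $k$-points $c$ of $\fC$ above the generic point, and each $p_2(c)$ specializes to a point of $\overline Y$. Choose $E'$ so that it misses all these specializations, for all $\nu$, and misses the images under $p_2$ of the generic points of $\fC$.

The set $p_1(p_2^{-1}(E'))$ is then nowhere dense in $Y$. So the closure of its image in $X_{\F_p}$ contains no generic point of $X_{\F_p}$ or of $H$. Choose $E$ containing this closure and $D_{\F_p}$.

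Let $x$ be a generator of $A_{E'}$ of degree $w$. Modulo $p$ it is a section of $\cO(w(H+E'))$. By the choice of $E'$ and Lemma \ref{hasse},
\[
\nu\big(x(p_2(c))\big)\geq-w\,h(G'_c)\geq-\rho w\,\nu(H).
\]
Let $a_j\in A_E$ be the coefficients of the characteristic polynomial of $p_2^*(x)^p$. Modulo $p$ and up to sign, they are the elementary symmetric functions of the $x(p_2(c))^p$, taken with multiplicities. So $a_j$ mod $p$ has poles along $H$ bounded by $jp\rho wH$. Now replace $E$ by a large multiple. This does not change the ring $A_E$, and it ensures that the poles of the finitely many $a_j$ along $E$ are bounded by $E$.
\end{proof}

\subsection{The estimate}

\begin{thm}\label{contract}
Give $f_{i\beta}\in S'_\kappa(\Lambda)$ the degree $d_i+K|\beta|$. For all $K$ sufficiently large in terms of $\sT$, the operator $\sT$ is controlled. If $\sT=U$, it is $1/2$-controlled.
\end{thm}

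\begin{proof}
Let $\rho=1/2$ if $\sT=U$, and $\rho=1$ otherwise. Choose $E,E'$ as in Lemma \ref{charts}, and write $A,A',\theta,\theta'$ for the attached objects. The space $\cZ$ is an Igusa space over $B$. Let $\mu$ be a retraction for it, as in Proposition \ref{retraction}.

Write $\widetilde f=\theta'x'$ over $\Ig_{E'}$, and $\widetilde{f^\phi}=\theta x^\phi$ with $x^\phi\in\wh B\hot V_\Lambda$. By \eqref{T} we have $\widetilde{\sT f}=\theta\,\tau(x^\phi)$ over $\Ig_E$. For $\iota\in\cZ$ and $\gamma\in I^-$ we have $f^\phi(\gamma\iota)=f(a\gamma a^{-1}\iota')$. This says that $\widetilde{f^\phi}(\iota)=t_a\widetilde f(\iota')$. Hence, on $\cZ$,
\[
x^\phi=\theta(\iota)^{-1}\,t_a\,\theta'(\iota')\,p_2^*x'.
\]
Both $\theta(\iota)^{-1}$ and $\theta'(\iota')$ lie in $\cO(\cZ)^\dagger(\Omega)$, the second by Proposition \ref{isogeny}. Apply $\mu$, which fixes $x^\phi$. We find that $x'\mapsto\tau(x^\phi)$ is the restriction of a map $\sT_{\mathrm{loc}}:\wh A'\hot V_\Lambda\to\wh A\hot V_\Lambda$. This map is a sum over $n,n'\geq0$ of finitely many terms
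\[
e'\otimes\Phi\longmapsto\tau(b\cdot p_2^*e')\otimes\xi t_a\xi'\Phi,
\]
with $b\in\wh B_C(C(n+n'+1))$, $\xi\in\fa^n$ and $\xi'\in\fa^{n'}$.

Consider the matrix entry of such a term from $(j,\beta')$ to $(i,\beta)$, where $i$ and $j$ index the bases of $\wh A$ and $\wh A'$. It is a product $u\lambda$, where $u\in\Z_p$ is a coordinate of $\tau(b\cdot p_2^*e'_j)$ and $\lambda=(\xi t_a\xi')_{\beta\beta'}$. By Lemmas \ref{basis}, \ref{trace} and \ref{charts},
\[
d_i\leq\rho\,d_j+C_1(1+n+n'+v_p(u)),
\]
with $C_1$ independent of $K$. Three applications of Lemma \ref{induced} give
\[
|\beta|+\frac{n+n'}{2\ell}\leq\rho|\beta'|+v(\lambda)+2.
\]
If $K\geq2\ell C_1$, we may multiply the second inequality by $K$, add it to the first, and drop the terms in $n+n'$. This gives
\[
d_i+K|\beta|\leq\rho\,(d_j+K|\beta'|)+C_2(1+v_p(u)+v(\lambda)).
\]
So $\sT_{\mathrm{loc}}$ is $\rho$-controlled.

In the same way, the first inequality of Lemma \ref{induced} shows that a controlled matrix over $\Omega$ induces a controlled map on $\wh\bigoplus V_\Lambda$, for $K$ large. By Theorem \ref{free}.ii, $\sT$ is the composite of $\sT_{\mathrm{loc}}$ with two such maps, namely the restriction to $\Ig_{E'}$ and a left inverse of the restriction to $\Ig_E$. The theorem follows.
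\end{proof}

\begin{cor}\label{katz}
The module $S_\kappa(\Lambda)$ is a based module, with a basis $(f_\nu)_{\nu\geq1}$ and degrees $w_1\leq w_2\leq\cdots$, such that:

i. $w_\nu\geq c\,\nu^{1/g^2}-C$ for some $c>0$.

ii. $U$ is $1/2$-controlled.

iii. For every weight $\kappa:\Lambda\to R$ we have $S_\kappa(R)=\wh\bigoplus Rf_\nu$. The submodule $S^\dagger_\kappa(R)$ consists of the elements whose coordinates decay exponentially, and it is Hecke-stable.
\end{cor}

\begin{proof}
By \eqref{eps}, controlled matrices over $\Lambda$ preserve exponentially decaying families in $R$. Exponential decay in $d_i+K|\beta|$ does not depend on $K$. So Proposition \ref{decay} and Theorem \ref{contract} show that every Hecke operator preserves overconvergence.

Now fix $K$ large enough for $U$ and for all $\delta\in\Delta$. The projector from $S'_\kappa(\Lambda)$ onto $S_\kappa(\Lambda)$ is controlled, so Lemma \ref{perturb}.ii gives a basis satisfying ii and iii. By Theorem \ref{free}.i, the number of $(i,\beta)$ of degree $\leq n$ is $O(n^{g(g+1)/2+g(g-1)/2})=O(n^{g^2})$. This gives i.
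\end{proof}

\section{Comparison in characteristic \texorpdfstring{$0$}{0}}

In this section $R$ is an affinoid $\Q_p$-algebra, and analytic spaces are Berkovich spaces. We show that the overconvergent forms of \S4 are germs of analytic functions along the Igusa tower. For modular curves, this way of viewing overconvergent forms appears in \cite{GPR23}.

\subsection{Analytic continuation}

Let $E$ be a chart. Let $\cD$ be the algebra of \S3.1, formed over the finitely generated algebra $A^0_E$, whose generators we put in degree $1$. In characteristic $0$ a homomorphism of formal groups is the same as a map of Lie algebras. So $\cD[1/p]$ is the polynomial ring over $A^0_E[1/p]$ in the linear coefficients of $\iota$. The spectrum of $\wh\cD[1/p]$ is the compact subset $\cK'$ of $(\Spec\cD[1/p])^{\an}$ on which all generators have absolute value $\leq1$.

\begin{prop}\label{germs}
Let $\cU$ run through the affinoid neighborhoods of $\cK'$. Then restriction induces a bijection
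\[
\varinjlim_{\cU}\cO(\cU)\hot R\longrightarrow\wh\cD^\dagger(R).
\]
\end{prop}

\begin{proof}
For $n\geq1$ and rational $\delta>0$, let $\cU(n,\delta)$ be the affinoid on which the generators of degree $\leq n$ have absolute value $\leq p^\delta$. These are compact neighborhoods of $\cK'$ with intersection $\cK'$, so they are cofinal. A function on $\cU(n,\delta)$ is a power series in finitely many generators with exponentially decaying coefficients. So its restriction lies in $\wh\cD^\dagger(R)$.

\textbf{Claim.} For every $\eta>0$ there is a neighborhood of $\cK'$ on which every generator of degree $w$ has absolute value $\leq p^{\eta w}$.

At a point of $\cU(n,\delta)$, write $1+\iota^*W_k=\exp(l)$, where $l$ is the primitive of an invariant differential. By Lemma \ref{series}.ii, applied to a basis of the invariant differentials, the coefficients of order $m$ of $l$ are bounded by $mp^{C\delta m}$. Here $C\geq1$ is independent of $n$ and $\delta$. Let $\iota_n$ be the truncation of $\iota^*W_k$ at order $n$. Its coefficients are bounded by $p^\delta$, so $\log(1+\iota_n)$ satisfies the same bound as $l$. The difference $u=l-\log(1+\iota_n)$ has no terms of order $\leq n$. Choose $\delta\leq\eta/2C$. The Gauss norm of $u$ at radius $p^{-\eta}$ is then at most $\sup_{m>n}mp^{-\eta m/2}$, which is $\leq1/p$ for $n$ large. Hence $1+\iota^*W_k=(1+\iota_n)\exp(u)$ has Gauss norm $\leq1$ at this radius. This proves the claim.

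By the claim, the series defining an element of $\wh\cD^\dagger(R)$ converges on some $\cU$. This proves surjectivity.

For injectivity, discard the connected components of $\cU$ which miss $\cK'$. We show that restriction is then injective on $\cO(\cU)\hot R$. Choosing a Banach basis of $R$, we may assume $R=\Q_p$. Each component of $\cU$ meets $\cK'$ in a nonempty open and closed set, which is the generic fiber of an open and closed part of $\Spf\wh\cD$. Choose an $\overline\F_p$-point of this part, and extend scalars to $W(\overline\F_p)[1/p]$. Over the residue polydisc of its image in $X$ the Igusa tower is trivial. So there are analytic coordinates in which the ambient space is the product of this polydisc with $\mathbf A^{g^2}$, and $\cK'$ is its product with $\mathrm M_g(\Z_p)$. A function vanishing on $\cK'$ therefore has zero Taylor series at a point of each component. Since $\cU$ is smooth, it is zero.
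\end{proof}

\subsection{The forms of Andreatta, Iovita and Pilloni}

Let $\mathcal F\to X_{\Q_p}$ be the torsor of bases of $\omega$. The differential of $\iota$ identifies the generic fiber of $\Ig$ with a compact subset $\cK\subset\mathcal F^{\an}$. It is the union of the generic fibers $\cK_E$ of finitely many $\Ig_E$, and $\cK_E$ is open and closed in the corresponding $\cK'$.

We recall the definition of \cite[\S5]{AIP15} in these terms. Suppose $G$ has Hodge height at most $v$, where $v>0$ is small enough for the canonical subgroup of level $n$ to exist. A basis of the Cartier dual of this subgroup gives, through the Hodge--Tate map, an approximate basis of a lattice in $\omega$. Let $\mathcal F(v,w)\subset\mathcal F^{\an}$ be the locus of bases of the lattice which are congruent modulo $p^w$ to one of these, where $w<n$ is in the range allowed in loc.\ cit. The $w$-analytic, $v$-overconvergent cusp forms of weight $\kappa$ are the analytic functions on $\mathcal F(v,w)$ which vanish along $D$, and which transform by $\kappa^{-1}$ under the thickening of $\bB$ of radius $p^{-w}$. Their direct limit as $v\to0$ and $w\to\infty$ is the module of locally analytic overconvergent cusp forms.

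\begin{thm}\label{comparison}
Let $\kappa:\Lambda\to R$ be an affinoid open or a point of the rigid weight space. Restriction to $\cK$ is a Hecke-equivariant isomorphism from the module of locally analytic overconvergent cusp forms of weight $\kappa$ onto $S^\dagger_\kappa(R)$.
\end{thm}

\begin{proof}
The $\mathcal F(v,w)$ are compact. They are defined by inequalities which hold strictly on $\cK$, so they are neighborhoods of $\cK$. They decrease, and their intersection is $\cK$. Hence they are cofinal among all neighborhoods of $\cK$. So the direct limit is the module of germs along $\cK$ which vanish along $D$ and satisfy $f(bx)=\kappa(b)^{-1}f(x)$ on a neighborhood of $\bB\times\cK$.

By Proposition \ref{germs}, restriction maps this module injectively to $S^\dagger_\kappa(R)$. Conversely, let $f\in S^\dagger_\kappa(R)$. By Propositions \ref{decay} and \ref{germs}, it extends uniquely to a germ along each $\cK_E$, and this germ is divisible by $z$. By uniqueness, the germs agree along $\cK_E\cap\cK_{E'}=\cK_{E+E'}$. So they glue to a germ along $\cK$. The germ $f(bx)-\kappa(b)^{-1}f(x)$ vanishes on $\bB\times\cK$. It is therefore zero, by the Taylor series argument in the proof of Proposition \ref{germs}.

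Finally, the Hecke operators of \cite[\S6]{AIP15} are defined by the correspondences and normalizations of \S5.1, so they restrict on $\cK$ to the operators \eqref{T}.
\end{proof}

\section{The main theorem}

We now assemble the results of \S5 and \S6, and then give two consequences.

\begin{proof}[Proof of the theorem of the introduction]
Take the basis of Corollary \ref{katz}, and let $(U_{\nu\nu'})$ be the matrix of $U$. Then
\begin{equation}\label{U}
v(U_{\nu\nu'})\geq(w_\nu-w_{\nu'}/2)/C_0-1
\end{equation}
for some $C_0$.

(1) For $r>0$ put
\[
S_{\kappa,r}(R)=\Big\{\sum x_\nu f_\nu:v(x_\nu)-rw_\nu\to\infty\Big\}.
\]
This is a Banach module with orthonormal basis $\varpi^{\lfloor rw_\nu\rfloor}f_\nu$. It commutes with completed base change, provided the same $\varpi$ is used. The union of these modules is $S^\dagger_\kappa(R)$, which is Hecke-stable, by Corollary \ref{katz}. Let $r\leq r_0:=\epsilon/2C_0$. By \eqref{eps}, \eqref{U} and the bound $v(U_{\nu\nu'})\geq0$, we have
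\[
v(\kappa(U_{\nu\nu'}))\geq2rw_\nu-rw_{\nu'}-C.
\]
So $U$ maps $S_{\kappa,r}(R)$ continuously to $S_{\kappa,3r/2}(R)$, whose inclusion in $S_{\kappa,r}(R)$ is compact.

(2) Let $(-1)^nc_n$ be the sum of the principal $n\times n$ minors of $(U_{\nu\nu'})$. By \eqref{U}, the minor with index set $J$ has valuation at least $\sum_{\nu\in J}w_\nu/2C_0-n$. So the sum converges in $\Lambda$, and Corollary \ref{katz}.i gives
\[
v(c_n)\geq\frac{w_1+\dots+w_n}{2C_0}-n\geq c\,n^{1+1/g^2}-Cn.
\]
Rescaling the basis does not change the principal minors. So $\kappa(P)$ is the Fredholm series of $U$ on $S_{\kappa,r}(R)$.

(3) This is Theorem \ref{comparison}.

(4) We use the spectral theory of compact operators over noetherian Tate rings, from \cite[App.~B]{AIP18} and \cite[\S\S2.2--2.3]{JN19}. By (2), $P$ is entire over $\cW$. Its zero locus $\mathscr Z\subset\cW\times\mathbf A^1$ is covered by the affinoids with rings $R[t]/Q$. Here $R$ is the ring of a connected affinoid open of $\cW$, and $\kappa(P)=QQ'$ is a factorization into coprime factors with constant term $1$, in which $Q$ is a polynomial with invertible leading coefficient. Let $Q^*$ be the reciprocal polynomial. Then the kernel $M_Q$ of $Q^*(U)$ on $S_{\kappa,r}(R)$ is a direct summand. It is projective of rank $\deg Q$, and its formation commutes with base change.

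On $M_Q$ the operator $U$ is invertible. Since $U$ improves $r$, the module $M_Q$ is independent of $r\leq r_0$. So it is the kernel of $Q^*(U)$ on $S^\dagger_\kappa(R)$, and it is Hecke-stable. The $M_Q$ glue to a coherent sheaf on $\mathscr Z$. The $R$-subalgebras $\mathbb T_Q\subset\mathrm{End}_R(M_Q)$ generated by the Hecke operators glue to a coherent sheaf of algebras, and we let $\mathcal E$ be its relative adic spectrum. As usual, the geometric points of $\mathcal E$ above a weight correspond to the systems of eigenvalues of finite slope in $S^\dagger_\kappa$.

The ring $R$ is a regular domain of dimension $g$ in which $p\neq0$, and $\mathbb T_Q$ is finite and torsionfree over it. Hence $\mathcal E$ is equidimensional of dimension $g$, and its locus $p\neq0$ is Zariski dense. By (3), the series $P$ and the Fredholm series of \cite{AIP15} have the same zeros, with multiplicities, at every rigid point. So they are equal. Again by (3), the modules $M_Q$ and their Hecke actions agree with those of loc.\ cit. The two eigenvarieties therefore coincide where $p\neq0$.
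\end{proof}

\begin{cor}\label{slopes}
There is a constant $C$, depending only on $p$, $g$ and $N$, with the following property. Let $\kappa$ be a weight with values in a complete valued field $(k,\mathrm{val})$ of any characteristic, and let
\[
\delta=\min\big(\mathrm{val}(p),\mathrm{val}(\kappa(T_1)),\dots,\mathrm{val}(\kappa(T_g))\big).
\]
Then for $h\geq0$ the operator $U$ has at most $C(1+h/\delta)^{g^2}$ eigenvalues of valuation $\leq h$ on $S^\dagger_\kappa(k)$, counted with multiplicity.
\end{cor}

\begin{proof}
If there are $n$ of them, the Newton polygon of $\kappa(P)$ has a vertex at $n$. Hence $nh\geq\mathrm{val}(\kappa(c_n))\geq\delta(c\,n^{1+1/g^2}-Cn)$.
\end{proof}

The next result uses the interpolation of the symmetric cube, which was studied in characteristic $0$ by Conti \cite{Con19}.

\begin{prop}\label{example}
Let $g=2$. For a suitable $\chi$ there is a weight $\kappa:\Lambda\to\F_p((T))$ for which $U$ has infinitely many nonzero eigenvalues on $S^\dagger_\kappa$. All but finitely many of them have positive valuation.
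\end{prop}

\begin{proof}
Fix a component of even weights for $\GL_2$. Let $P_1\in\Z_p[[T]][[t]]$ be the Fredholm series of $U_p$ on overconvergent elliptic cusp forms of tame level $1$. It is entire over the adic weight space \cite{AIP18}, and by Bergdall--Pollack \cite{BP16} its reduction modulo $p$ is not a polynomial. Let $\xi:\Lambda\to\Z_p[[T]]$ and $\chi$ interpolate $k\mapsto(2k-1,k+1)$.

Let $f$ be a cuspidal eigenform of level $1$ and weight $k$, and let $\alpha,\alpha'$ be the roots of its Hecke polynomial at $p$. By \cite{RS07}, its symmetric cube is a Siegel cusp form of level $1$ and weight $(2k-1,k+1)$. This form has a refinement at $p$ on which $U_2=\alpha^3$ and $U_1=p^{1-k}\alpha^3\cdot\alpha^2\alpha'=\alpha^4$; see \cite[\S3]{Con19}. So the function $\xi(P)(t^7)$ vanishes at the point $(k,\alpha^{-1})$ of the spectral curve $P_1=0$.

Such points are Zariski dense in the locus $p\neq0$ of this curve, by Coleman's classicality theorem. That locus is Zariski dense in the curve, which is flat over weight space. So $\xi(P)(t^7)$ vanishes at all points of the curve, including the infinitely many zeros of $P_1$ over $\F_p((T))$. We take for $\kappa$ the reduction of $\xi$ modulo $p$. The last assertion follows from Corollary \ref{slopes}.
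\end{proof}

\section{Appendix: growth rings and controlled maps}

Here we prove the five algebraic lemmas of \S2.

\subsection{Growth rings}

\begin{proof}[Proof of Lemma \ref{hens}]
We have $p\cO_C(C)\subset\cO_C(0)$, and $\cO_C(0)$ is a closed subring. So a power series over $\Z$, evaluated at finitely many elements of $p\cO^\dagger$, takes its value in $\cO^\dagger$. In particular $1+p\cO^\dagger$ consists of units. Also, a polynomial $t^n(t-1)+a_nt^n+\dots+a_0$ with $a_i\in p\cO^\dagger$ has a root in $1+p\cO^\dagger$, since the universal such polynomial has a root in $1+(a_0,\dots,a_n)\Z[[a_0,\dots,a_n]]$. These two properties characterize henselian pairs \cite[Tag 09XI]{Sta}.

Suppose $\cO$ is the completion of a subalgebra $\cO_0\subset\cO^\dagger$ containing the generators. Then $\cO^\dagger=\cO_0+p\cO^\dagger$. So in $\cO_0/p\to\cO^\dagger/p\to\cO/p$ the first map is surjective and the composite is bijective. Hence $\cO^\dagger/p=\cO/p$, and the statements on idempotents and units follow from henselianity. For a direct factor $e\cO$ we have $e\in\cO^\dagger$ and $(e\cO)^\dagger=e\cO^\dagger$, so the same conclusions hold.
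\end{proof}

\begin{proof}[Proof of Lemma \ref{series}]
i. If a tuple $s$ is moderate with constant $C$, then the coefficient of $Z^\alpha$ in $s^\beta$ lies in $\cO_C(C|\alpha|)$, and it vanishes if $|\beta|>|\alpha|$. This treats composition. For inversion we may assume that the linear part is the identity. The coefficient of $Z^\alpha$ in the inverse is then an integer combination of products of coefficients of orders $n_1,\dots,n_m\geq2$, with $\sum(n_j-1)=|\alpha|-1$. Since $\sum n_j\leq2|\alpha|$, the inverse is moderate.

ii. Present the algebra with generators $Y_1,\dots,Y_m$ over $B[Z]$ and $m$ equations with invertible Jacobian, in such a way that the section is $Y=0$. After a $B$-linear change, the equations read $Y=Q(Z,Y)$, with $Q$ a tuple of polynomials in the ideal $(Z)+(Y)^2$. Every monomial $Z^\beta Y^\delta$ of $Q$ has $2|\beta|+|\delta|\geq2$. By induction on $|\alpha|$, the coefficient of $Z^\alpha$ in $Y$ is therefore an integer polynomial of degree $\leq2|\alpha|-1$ in the coefficients of $Q$. The claim follows because $f$ is a polynomial in $Z$ and $Y$.
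\end{proof}

\subsection{Controlled maps}

\begin{proof}[Proof of Lemma \ref{perturb}]
A controlled matrix over $\F_p$ lifts to a controlled matrix, by lifting its nonzero entries. Suppose $u$ is a controlled endomorphism with zero reduction. Then $d_i\leq d_j+2Cv(u_{ij})$. This inequality is preserved, with the same constant, under products and convergent sums. So $1-u$ has the controlled inverse $\sum u^k$. These two remarks prove i.

For ii, let $e$ be the idempotent. Choose a basis of $\overline e\,\overline M$ adapted to the induced filtration, and let $M'$ be the based module with the same degrees. Lift the inclusion and the projection to controlled maps $j:M'\to M$ and $q:M\to M'$. Then $qej$ reduces to the identity, so it has a controlled inverse. Put $j'=ej$ and $q'=(qej)^{-1}qe$. Then $q'j'=1$, and $e-j'q'$ is an idempotent with zero reduction. Hence $e=j'q'$.

For iii, we use induction on $m$. If $m>0$, the reduction of $d:M^{m-1}\to M^m$ has a controlled right inverse. By i, $d$ has a controlled right inverse $s$. The complex is then the direct sum of the contractible complex $s(M^m)\to M^m$ and of $M^0\to\dots\to M^{m-2}\to\ker d$. The kernel of $d$ is the image of the controlled idempotent $1-sd$. By ii, the shorter complex again satisfies the hypothesis.
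\end{proof}

\subsection{Dagger algebras}

\begin{proof}[Proof of Lemma \ref{basis}]
Write $A=\Z_p[x]^\dagger/J$. Choose a monomial order refining the degree, and a Gr\"obner basis of the image of $J$ in $\F_p[x]$. Let $(e_i)$ be the standard monomials. They form a basis of $A/p$, and hence a topological basis of $\wh A$. Lifting the Gr\"obner basis to $J$ gives finitely many relations $x^\beta=q+ph$ in $A$, where $q$ is a combination of monomials smaller than $x^\beta$. For $C$ large, each $ph$ lies in $\sum_{m\geq1}p^mF_{Cm}$. The division algorithm then gives
\[
F_n\subset\sum_{d_i\leq n}\Z_pe_i+\sum_{m\geq1}p^mF_{n+Cm}.
\]
Iterating this inclusion shows that the elements of $\wh A_C(n)$ have the stated form. The converse is clear.

The description of $A^\dagger(M)$ follows. So does the statement on multiplication, since $F_{C(n+1)}\cdot e_j\subset F_{d_j+C(n+1)}$. Finally, a homomorphism which respects the $F_n$ modulo $p$ sends a generator of degree $w$ into $F_w+pA'$. There are finitely many generators, so their images lie in the $\wh A'_C(w)$ for a single $C$. Hence the image of $e_j$ lies in $\wh A'_C(d_j)$.
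\end{proof}

\begin{proof}[Proof of Lemma \ref{trace}]
For $C_1$ large we have $a_k\in\wh A_{C_1}(kp\rho w)$. By induction on $n$, the element $u(x)^{pn}$ is a combination of the $u(x)^{pj}$, $0\leq j<m$, with coefficients in $\wh A_{C_1}((n-j)p\rho w)$. Taking products over the generators, we find a finite set $\Sigma\subset B$ such that
\[
u(F_d\wh A')\subset\sum_{b\in\Sigma}\wh A_{C_1}(\rho d)\,b\qquad\text{for all }d.
\]
It remains to see that each map $\tau(b\,\cdot):\wh B\to\wh A$ is moderate. As generators of $B$ we may take those of $A$ together with finitely many elements integral over $A$. The same argument then puts $F_n\wh B$ in $\sum_{b'}\wh A_{C_2}(C_2n)\,b'$, for a finite set of $b'\in B$. Since $\tau(bb')\in A$, the lemma follows.
\end{proof}

\end{document}
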